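\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbN}{\mathbb N}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\fH}{\mathfrak H}
\newcommand{\sE}{\mathsf E}
\newcommand{\vk}{\varkappa}
\newcommand{\re}{\mathrm e}
\newcommand{\ri}{\mathrm i}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Real}{Re}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The sharp norm bound]{A Short Proof of the Sharp Norm Bound in the
Subspace Perturbation Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

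\begin{abstract}
Let the spectrum of a self-adjoint, not necessarily bounded, operator $A$
consist of two parts $\sigma$ and $\Sigma$ at distance $d>0$, and let $V$ be a
bounded self-adjoint operator with $\|V\|<d/2$. Write $P$ for the spectral
projection of $A$ on $\sigma$ and $Q$ for that of $A+V$ on the closed
$\|V\|$-neighborhood of $\sigma$. We give a short self-contained proof of the
estimate
$$
\arcsin(\|P-Q\|)\le\frac{\pi}{2}\,\frac{\|V\|}{d}.
$$
It implies the bound $\arcsin(\|P-Q\|)\le M_\star(\|V\|/d)$ of Albeverio and
Motovilov, and it shows that $\|P-Q\|<1$ for all $\|V\|<d/2$, as they
conjectured. The proof rests on counting the sign changes of a periodic
function. It needs no Sylvester or Riccati equation, no triangle inequality for
angles, and no iteration. The example of a quantum particle on a circle shows
that equality can occur for every value of $\|V\|/d$ in $[0,\frac12)$.
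\end{abstract}

\maketitle

\section{Introduction}
\label{SIntro}

How far a spectral subspace of a self-adjoint operator can turn under a
perturbation of given size is a basic question of perturbation theory. We
consider it in the generic situation, where nothing is known about the relevant
part of the spectrum except its distance from the rest.

Let $A$ be a self-adjoint operator on a complex Hilbert space $\fH$ such that
\begin{equation}
\label{separ}
\spec(A)=\sigma\cup\Sigma,\qquad \dist(\sigma,\Sigma)=d>0,
\end{equation}
and let $L=A+V$, $\Dom(L)=\Dom(A)$, where $V$ is bounded and self-adjoint.
Every point of $\spec(L)$ is within distance $\|V\|$ of $\spec(A)$, that is,
\begin{equation}
\label{incl}
\spec(L)\subset\cO_{\|V\|}(\sigma)\cup\cO_{\|V\|}(\Sigma),
\end{equation}
where $\cO_r$ stands for the closed $r$-neighborhood (see
\cite[Theorem V.4.10]{Kato}). For $\|V\|<d/2$ the two neighborhoods are
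disjoint, and one wishes to compare the spectral projections $P=\sE_A(\sigma)$
and $Q=\sE_L\bigl(\cO_{\|V\|}(\sigma)\bigr)$. Albeverio and Motovilov \cite{AM}
put the problem in the form of two questions.
\begin{enumerate}
\item[\it(i)] {\it Does $\|V\|<d/2$ suffice for $\|P-Q\|<1$?}
\item[\it(ii)] {\it Which is the smallest function $M$, independent of $A$ and
$V$, such that $\arcsin(\|P-Q\|)\le M(\|V\|/d)$?}
\end{enumerate}

When one of the sets $\sigma$, $\Sigma$ misses the convex hull of the other,
the $\sin2\Theta$ theorem of Davis and Kahan \cite{DK} settles both questions,
with $M(x)=\frac12\arcsin(2x)$. Under \eqref{separ} alone, the inequality
$\|P-Q\|<1$ was obtained for $\|V\|<cd$ with $c=0.3889\ldots$ by Kostrykin,
Makarov, and Motovilov \cite{KMM}, and with $c=0.4323\ldots$ by Makarov and
Seelmann \cite{MS}. The main theorem of \cite{AM} (Theorem 5.4 there) states
that
\begin{equation}
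\label{AMbound}
\arcsin(\|P-Q\|)\le M_\star\left(\frac{\|V\|}{d}\right)
\quad\text{for }\ \|V\|<\frac d2,
\end{equation}
and that, as a result, $\|P-Q\|<1$ for $\|V\|<c_\star d$, where
$c_\star=0.454169\ldots$\,. The function $M_\star$ is defined on
$[\vk_n,\vk_{n+1})$, $n=0,1,2,\ldots$, by
\begin{equation}
\label{Mstar}
M_\star(x)=\frac n2\arcsin\left(\frac{4\pi}{\pi^2+4}\right)
+\frac12\arcsin\left(\frac{\pi(x-\vk_n)}{1-2\vk_n}\right),
\end{equation}
with $\vk_n=\frac12(1-q^n)$ and $q=\frac{\pi^2-4}{\pi^2+4}$. Seelmann
\cite{Seel18} optimized the method of \cite{AM} and reached
$c=0.454839\ldots$\,, which is the best earlier constant known to us.

The shortest route to \eqref{AMbound} that we know of is Seelmann's
\cite{Seel14,Seel18}. It has four stages.
\begin{enumerate}
\item[(a)] The estimate
\begin{equation}
\label{linear}
\|\sE_A(\sigma)\sE_B(\Omega)\|\le\frac\pi2\,
\frac{\|B-A\|}{\dist(\sigma,\Omega)}
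\end{equation}
is imported from the theory of the Sylvester equation. It depends on the
integral formula of Bhatia, Davis, and McIntosh \cite{BDM} and on an extremal
problem for Fourier transforms solved by Sz.-Nagy and Strausz \cite{SN}.
\item[(b)] A reflection and a continuity argument turn \eqref{linear} into a
bound valid for $\|V\|\le d/\pi$.
\item[(c)] The quantity $\arcsin(\|P-Q\|)$ is shown, or quoted from
\cite{Brown}, to satisfy the triangle inequality.
\item[(d)] The perturbation is switched on in suitably chosen portions, and (b)
is applied to each of them while the shrinking gap is tracked.
\end{enumerate}

Our observation is that \eqref{linear} stays true when its left-hand side is
replaced by its arcsine, and that this stronger inequality has an elementary
proof. Stage (b) then covers all $\|V\|<d/2$ at once, and stages (c) and (d)
disappear. The outcome is
\begin{equation}
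\label{main}
\arcsin(\|P-Q\|)\le\frac\pi2\,\frac{\|V\|}{d}
\quad\text{for }\ \|V\|<\frac d2.
\end{equation}
Since $\frac\pi2x\le M_\star(x)$, this proves \eqref{AMbound}. It also answers
(i) in the affirmative, and the answer to (ii) turns out to be
$M(x)=\frac\pi2x$. From operator theory we use only the spectral theorem and the
inclusion \eqref{incl}.

Several ingredients are borrowed. The reflection is due to Davis and Kahan
\cite[Section 7]{DK}, and we use it and the continuity argument in the same way
as Seelmann \cite[Section 2]{Seel14}. Fourier analysis of the two unitary groups
was brought into the subject in \cite{BDM}. The differential inequality
\eqref{speed} below is of the Mandelstam--Tamm type \cite{MT}. Lemma \ref{LBohr}
is a nonlinear variant of the Bohr--Favard inequality \cite{Bohr,Favard}. Its
proof uses the classical device of comparison with an extremal function (cf.\
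H\"ormander's treatment of Bohr's inequality \cite{Hor}) and the standard proof
of the Sturm--Hurwitz theorem (see \cite[Section 1]{EN}). What we believe to be
new is Theorem \ref{Tangle}, its derivation from that lemma, and its consequence
\eqref{main}.

The material is arranged as follows. Section \ref{SPrel} contains two facts on
pairs of projections and the lemma on periodic functions. The arcsine form of
\eqref{linear} is proved in Section \ref{SSin}, and the resulting $\sin2\theta$
estimate in Section \ref{SSin2}. In Section \ref{SMain} we obtain \eqref{main}
and \eqref{AMbound}. Section \ref{SEx}, on which the proof does not depend,
shows that \eqref{main} is sharp.

Throughout, $\sE_T(\cdot)$ is the spectral measure of a self-adjoint operator
$T$, $I$ is the identity, and $P^\perp=I-P$. The integer part of a real number
$\lambda$ is $\lfloor\lambda\rfloor$. A trigonometric polynomial of degree at
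most $m$ is a linear combination of the functions $\re^{\ri kt}$, $k\in\bbZ$,
$|k|\le m$.

\section{Preliminaries}
\label{SPrel}

We measure the distance between subspaces as in \cite[Section 2]{AM}.

\begin{definition}
The \emph{maximal angle} between the ranges of two orthogonal projections $P$
and $Q$ is $\theta(P,Q)=\arcsin(\|P-Q\|)\in[0,\frac\pi2]$.
\end{definition}

Both parts of the next lemma are well known (cf.\ \cite{DK,Seel14}).

\begin{lemma}
\label{LProj}
Let $P$ and $Q$ be orthogonal projections, $\theta=\theta(P,Q)$, and $K=2Q-I$.
Then
\begin{align}
\label{maxPQ}
\|P-Q\|&\le\max\bigl\{\|PQ^\perp\|,\|P^\perp Q\|\bigr\},\\
\label{double}
\sin2\theta&\le\|P-KPK\|.
\end{align}
\end{lemma}

\begin{proof}
For $y\in\fH$ we have $\|(P-Q)y\|^2=\|PQ^\perp y\|^2+\|P^\perp Qy\|^2$ and
$\|y\|^2=\|Q^\perp y\|^2+\|Qy\|^2$. This gives \eqref{maxPQ}.

Put $J=2P-I$. The unitary operator $U=JK$ satisfies
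$\|I-U\|=\|J-K\|=2\sin\theta$, so one of the points $\re^{\pm2\ri\theta}$ belongs
to its spectrum. Hence
\[
2\|P-KPK\|=\|J-KJK\|=\|I-U^2\|\ge|1-\re^{4\ri\theta}|=2\sin2\theta.
\qedhere
\]
\end{proof}

The following lemma differs from the Bohr--Favard inequality in that the low
harmonics are absent from $\sin\varphi$ rather than from $\varphi$.

\begin{lemma}
\label{LBohr}
Let $N\in\bbN$ and $\varepsilon>0$. Assume that
$\varphi:\bbR\to(-\frac\pi2,\frac\pi2)$ is a $2\pi$-periodic $C^1$ function with
$|\varphi'|<\varepsilon$, and that $\sin\varphi$ is orthogonal on $[0,2\pi]$ to
all trigonometric polynomials of degree at most $N-1$. Then
$$
\varphi(0)\le\frac{\pi\varepsilon}{2N}.
$$
\end{lemma}

\begin{proof}
Let $\psi$ be the $\frac{2\pi}{N}$-periodic zigzag function given by
\begin{equation}
\label{zigzag}
\psi(t)=\varepsilon\left(\frac{\pi}{2N}-|t|\right),\qquad |t|\le\frac\pi N.
\end{equation}
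Since $\psi(t+\frac\pi N)=-\psi(t)$, only odd multiples of $N$ occur as
frequencies in the Fourier series of $\sin\psi$. Therefore
$g=\sin\varphi-\sin\psi$ is orthogonal to all trigonometric polynomials of
degree at most $N-1$.

Suppose that $\varphi(0)>\psi(0)=\frac{\pi\varepsilon}{2N}$. Then
$|\psi|\le\psi(0)<\frac\pi2$, so $g$ has everywhere the same sign as
$\varphi-\psi$. Because $|\varphi'|<\varepsilon$, the difference $\varphi-\psi$
is strictly monotone on each interval $[\frac{j\pi}{N},\frac{(j+1)\pi}{N}]$,
$j\in\bbZ$. It decreases on $[-\frac\pi N,0]$ and increases on $[0,\frac\pi N]$,
and so is positive on these two intervals. Consequently $g$ has at most $2N-2$
zeros in $[0,2\pi]$.

As $g(0)=g(2\pi)>0$, the points of $(0,2\pi)$ where $g$ changes sign are even in
number. Call them $t_1,\ldots,t_{2m}$, where $0\le m\le N-1$. The function
$$
p(t)=\prod_{j=1}^{2m}\sin\frac{t-t_j}{2}
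$$
is a trigonometric polynomial of degree at most $m$, and it changes sign in
$(0,2\pi)$ at exactly the same points. Thus $gp$ is of one sign on $[0,2\pi]$
apart from finitely many zeros. This contradicts the orthogonality of $g$ and
$p$.
\end{proof}

\section{A strengthening of the generic $\sin\theta$ bound}
\label{SSin}

We now prove the arcsine form of \eqref{linear}. Rounding the two operators to
operators with integer spectrum makes their unitary groups periodic, and then
Lemma \ref{LBohr} applies.

\begin{theorem}
\label{Tangle}
Let $A$ be a self-adjoint operator and $B=A+W$, $\Dom(B)=\Dom(A)$, with $W$
bounded and self-adjoint. If $\sigma,\Omega\subset\bbR$ are Borel sets and
$\dist(\sigma,\Omega)\ge\delta>0$, then
\begin{equation}
\label{angle}
\arcsin\bigl(\|\sE_A(\sigma)\sE_B(\Omega)\|\bigr)\le
\frac\pi2\,\frac{\|W\|}{\delta}.
\end{equation}
\end{theorem}

\begin{proof}
It is enough to show that
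\begin{equation}
\label{uv}
\arcsin\bigl(\Real\langle u,v\rangle\bigr)\le\frac\pi2\,\frac{\|W\|}{\delta}
\end{equation}
for all $u\in\Ran\sE_A(\sigma)$ and $v\in\Ran\sE_B(\Omega)$ with $\|u\|=1$ and
$\|v\|<1$. By density we may assume in doing so that $\sigma$ and $\Omega$ are
bounded.

Fix $N\in\bbN$ and use the functional calculus to define
$$
A_N=\lfloor NA/\delta\rfloor,\qquad B_N=\lfloor NB/\delta\rfloor.
$$
These self-adjoint operators have domain $\Dom(A)$. They are obtained from
$NA/\delta$ and $NB/\delta$ by subtracting operators that lie between $0$ and
$I$. Hence $A_N-B_N$ extends to a bounded self-adjoint operator $C$ with
$$
\|C\|\le\varepsilon:=N\|W\|/\delta+1.
$$
Put
$$
a(t)=\re^{\ri tA_N}u,\qquad b(t)=\re^{\ri tB_N}v,\qquad
f(t)=\Real\langle a(t),b(t)\rangle.
$$

The vector $u$ is a finite sum of eigenvectors of $A_N$ with eigenvalues of the
form $j=\lfloor N\lambda/\delta\rfloor$, $\lambda\in\sigma$. Likewise, $v$ is a
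finite sum of eigenvectors of $B_N$ with eigenvalues
$k=\lfloor N\mu/\delta\rfloor$, $\mu\in\Omega$. From $|\lambda-\mu|\ge\delta$ it
follows that $|j-k|\ge N$. Thus $f$ is a trigonometric polynomial whose
frequencies $\pm(j-k)$ all have modulus at least $N$.

Next, $a(t),b(t)\in\Dom(A)$, $\|a(t)\|=1$, and $\|b(t)\|=\|v\|<1$. In
particular, $|f|<1$. Since $\langle Ca,a\rangle$ is real,
$$
f'=\Real\langle\ri Ca,b\rangle=\Real\langle\ri Ca,\,b-fa\rangle,
$$
while $\|b-fa\|^2=\|v\|^2-f^2<1-f^2$. Therefore
\begin{equation}
\label{speed}
|f'|<\varepsilon\sqrt{1-f^2}.
\end{equation}

So $\varphi=\arcsin f$ satisfies the hypotheses of Lemma \ref{LBohr}, and
$$
\arcsin\bigl(\Real\langle u,v\rangle\bigr)=\varphi(0)\le
\frac\pi2\left(\frac{\|W\|}{\delta}+\frac1N\right).
$$
Letting $N\to\infty$ we obtain \eqref{uv}.
\end{proof}

Two applications of Theorem \ref{Tangle}, combined with \eqref{maxPQ}, give the
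form in which it will be used.

\begin{corollary}
\label{Csym}
Let $A$, $B$, and $W$ be as in Theorem \ref{Tangle}. Let
$\spec(A)\subset\sigma\cup\Sigma$ and $\spec(B)\subset\omega\cup\Omega$, each
union being a disjoint union of Borel sets. If $\dist(\sigma,\Omega)$ and
$\dist(\Sigma,\omega)$ are both at least $\delta>0$, then
$$
\theta\bigl(\sE_A(\sigma),\sE_B(\omega)\bigr)\le\frac\pi2\,\frac{\|W\|}{\delta}.
$$
\end{corollary}

\section{A generic $\sin2\theta$ estimate}
\label{SSin2}

The next statement is the a priori estimate $\sin2\theta\le\pi\|V\|/d$ of
\cite[Corollary 4.3]{AM} with the right-hand side replaced by its sine. That
estimate gives no information once $\|V\|\ge d/\pi$, whereas the present one is
nontrivial for all $\|V\|<d/2$.

\begin{theorem}
\label{Tsin2}
Let the self-adjoint operator $A$ satisfy \eqref{separ}, and let
$P=\sE_A(\sigma)$. Assume that $V$ is bounded and self-adjoint with $\|V\|<d/2$.
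Then every spectral projection $Q$ of $L=A+V$ satisfies
\begin{equation}
\label{sin2}
\sin\bigl(2\theta(P,Q)\bigr)\le\sin\left(\frac{\pi\|V\|}{d}\right)<1.
\end{equation}
\end{theorem}

\begin{proof}
The self-adjoint unitary operator $K=2Q-I$ maps $\Dom(L)=\Dom(A)$ onto itself,
and $KLK=L$. Hence
$$
B:=KAK=A+(V-KVK),\qquad \|V-KVK\|\le2\|V\|.
$$
Moreover, $\spec(B)=\sigma\cup\Sigma$ and $\sE_B(\sigma)=KPK$. Corollary
\ref{Csym} with $\omega=\sigma$, $\Omega=\Sigma$, and $\delta=d$ yields
$\theta(P,KPK)\le\pi\|V\|/d<\frac\pi2$. Taking sines and using \eqref{double},
we get \eqref{sin2}.
\end{proof}

\section{The rotation bound by a single use of the $\sin2\theta$ estimate}
\label{SMain}

It remains to see that, for the perturbed spectral subspace, the angle in
\eqref{sin2} lies below $\frac\pi4$ and not above it.

\begin{theorem}
\label{TMain}
Let $A$ be a self-adjoint, not necessarily bounded, operator satisfying
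\eqref{separ}. Let $V$ be a bounded self-adjoint operator with $\|V\|<d/2$, and
let $L=A+V$, $\Dom(L)=\Dom(A)$. Then $P=\sE_A(\sigma)$ and
$Q=\sE_L\bigl(\cO_{\|V\|}(\sigma)\bigr)$ satisfy
\begin{equation}
\label{final}
\theta(P,Q)\le\frac\pi2\,\frac{\|V\|}{d}\le
M_\star\left(\frac{\|V\|}{d}\right),
\end{equation}
where $M_\star$ is given by \eqref{Mstar}. In particular,
$\theta(P,Q)<\frac\pi4$ for every such $V$, and a fortiori for
$\|V\|<c_\star d$.
\end{theorem}

\begin{proof}
For $s\in[0,1]$ let $Q_s=\sE_{A+sV}\bigl(\cO_{\|V\|}(\sigma)\bigr)$, so that
$Q_0=P$ and $Q_1=Q$. The sets $\cO_{\|V\|}(\sigma)$ and $\cO_{\|V\|}(\Sigma)$
are at distance at least $d-2\|V\|>0$, and by \eqref{incl} they cover the
spectrum of each $A+sV$. Thus Corollary \ref{Csym} gives
$$
\|Q_s-Q_r\|\le\frac\pi2\,\frac{|s-r|\,\|V\|}{d-2\|V\|},\qquad r,s\in[0,1],
$$
and the function $s\mapsto\theta(P,Q_s)$ is continuous. It vanishes at $s=0$. By
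Theorem \ref{Tsin2} applied to $sV$, it never takes the value $\frac\pi4$. Hence
$\theta(P,Q)<\frac\pi4$. Both $2\theta(P,Q)$ and $\pi\|V\|/d$ now lie in
$[0,\frac\pi2)$, so \eqref{sin2} is the first inequality in \eqref{final}.

For the second one, let $x\in[\vk_n,\vk_{n+1})$. We have $\arcsin y\ge y$ on
$[0,1]$, $0<1-2\vk_n\le1$, and $\vk_n\le\frac n2(1-q)=\frac{4n}{\pi^2+4}$.
Therefore
\[
M_\star(x)\ge\frac\pi2\,\frac{4n}{\pi^2+4}+\frac\pi2(x-\vk_n)\ge\frac\pi2\,x.
\qedhere
\]
\end{proof}

\begin{remark}
Writing $A=L-V$ gives the a posteriori version. If $\spec(L)=\omega\cup\Omega$
with $\dist(\omega,\Omega)=\delta>2\|V\|$, then the maximal angle between the
ranges of $\sE_L(\omega)$ and $\sE_A\bigl(\cO_{\|V\|}(\omega)\bigr)$ is at most
$\frac\pi2\|V\|/\delta$.
\end{remark}

\section{Quantum particle on a circle under a bounded perturbation}
\label{SEx}

The zigzag function \eqref{zigzag} also provides the extremal perturbation. Let
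$\fH=L_2(\bbR/2\pi\bbZ)$ and let $A=-\ri\frac{d}{dt}$ be the momentum operator,
defined on the periodic Sobolev space $W_2^1$. Its spectrum is $\bbZ$. Take for
$\sigma$ the even integers and for $\Sigma$ the odd ones. Then $d=1$, and
$J=2P-I$ is the shift $(Jy)(t)=y(t+\pi)$.

Given $x\in(0,\frac12)$, let $\psi$ be the function \eqref{zigzag} with $N=1$
and $\varepsilon=x$. Let $V$ be the operator of multiplication by $\psi'$, so
that $\|V\|=x$. Multiplication by $\re^{\ri\psi}$ maps $\Dom(A)$ onto itself,
and
$$
L=A+V=\re^{-\ri\psi}A\,\re^{\ri\psi}.
$$
Hence $\spec(L)=\bbZ$ and $Q=\re^{-\ri\psi}P\re^{\ri\psi}$. Since
$\psi(t+\pi)=-\psi(t)$, we have $2Q-I=\re^{-2\ri\psi}J$. It follows that
$$
\|P-Q\|=\frac12\max_t\bigl|1-\re^{-2\ri\psi(t)}\bigr|
=\max_t|\sin\psi(t)|=\sin\frac{\pi x}{2}.
$$
So \eqref{main} is an equality in this example, and the optimal function in
question (ii) is $M(x)=\frac\pi2x$ on the whole interval $[0,\frac12)$.

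\end{document}
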